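\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\e}{\mathbf e}
\newcommand{\n}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\title{Global Landau Damping for Stellar Dynamics on the Hyperbolic Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the gravitational Vlasov-Poisson system on the hyperbolic plane, with a
homogeneous equilibrium such as a Maxwellian at infinity. We prove that every solution of
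finite relative entropy whose phase-space density has supremum less than $1/(8\pi)$ returns
locally to the equilibrium, and that its gravitational field tends to zero. The entropy may
be arbitrarily large, and no regularity or symmetry is assumed. The constant $1/(8\pi)$ is
optimal and coincides with the threshold of the Jeans instability. For all bounded data of
finite entropy on a stable background, we show that the field relaxes to the set of fields
of steady states.
\end{abstract}

\maketitle

\section{Introduction}

A large population of stars that attract each other and never collide is described by a
phase-space density $f(t,x,v)\ge0$, transported by the force it generates. Suppose that the
stars fill a surface and that far away they follow a homogeneous equilibrium $\mu(E)$,
$E=|v|^2/2$, for instance a Maxwellian. Then $f$ obeys the gravitational Vlasov-Poisson system
\begin{equation}\label{VP}
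\partial_tf+\mathsf Xf+\nabla U\cdot\nabla_vf=0,\qquad
-\Delta U=\rho:=\int\big(f-\mu(E)\big)\,dv,
\end{equation}
where $\mathsf X$ generates the geodesic flow. The basic question is whether a disturbance
of $\mu$ dies out. In Euclidean space long waves grow, as J.\ Jeans found in 1902 for a fluid
model \cite{Jeans}. For plasmas, L.\ Landau discovered in 1946 that the linearized field can
decay although the equation is reversible \cite{Landau}. In 2011, C.\ Mouhot and C.\ Villani
proved nonlinear damping on the flat torus, for both signs of the force and for small
analytic or Gevrey perturbations \cite{MV}. In the whole space, damping is known for screened
interactions \cite{BMM,HNR} and for unscreened plasmas near the Poisson equilibrium
\cite{IPWW}; the Maxwellian plasma is the subject of the recent preprint \cite{Max}. These are
theorems about small perturbations. Large or rough ones need not be damped, because of the
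steady waves of I.\ Bernstein, J.\ Greene, and M.\ Kruskal \cite{BGK}, which Z.\ Lin and
C.\ Zeng found arbitrarily close to equilibrium in Sobolev norms of low order \cite{LZ}.

F.\ Diacu, S.\ Ibrahim, C.\ Lind, and S.\ Shen formulated the gravitational system on the
sphere and on the hyperbolic plane $\HH$, and asked whether stellar dynamics can distinguish
a curved space from a flat one \cite{DILS}. They obtained linear damping for a
one-dimensional model in which all stars move on a single geodesic. Since then, A.\ and
R.\ Velozo Ruiz have proved decay for free transport on asymptotically hyperbolic manifolds
\cite{VV}. Y.\ Chaubet, D.\ Han-Kwan, and G.\ Rivi\`ere have proved nonlinear damping near
vacuum, for smooth interaction kernels, on compact manifolds with Anosov geodesic flow
\cite{CHR}, and D.\ Fajman and L.\ Urban have studied expanding backgrounds \cite{FU}.

Here we treat the full nonlinear system \eqref{VP} on $\HH$, far from equilibrium. Our main
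result, Theorem \ref{main}, says that every solution of finite relative entropy with
\begin{equation}\label{threshold}
\|f(0)\|_{L^\infty}<\frac1{8\pi}
\end{equation}
satisfies, for all $2<q<\infty$,
$$
\sup_{y\in\HH}\int_{B(y,1)}\!\int|f(t)-\mu|\,dv\,dx+\|U(t)\|_{L^\infty}
+\|\nabla U(t)\|_{L^q}\longrightarrow0\qquad(t\to\infty).
$$
The data need only be measurable. Subject to \eqref{threshold}, one may empty a disc of any
radius, or add streams of any mass and speed. To our knowledge, this is the first theorem
on nonlinear Landau damping for large perturbations, without symmetry, of a non-zero
equilibrium.

The constant is sharp in two ways. Under any larger bound there are steady galaxies of
arbitrarily small entropy (Proposition \ref{galaxy}), and $\mu$ itself is Jeans unstable as
soon as $\mu(0)>1/(8\pi)$ (Proposition \ref{jeans}). For curvature $\kappa<0$ the threshold is
$|\kappa|/(8\pi)$, by scaling, so the phenomenon disappears in the flat limit. If
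$\mu(0)<1/(8\pi)$ and the data are merely bounded, we prove in Theorem \ref{relax} that all
late-time limits of the potential, observed from arbitrarily moving points, are potentials
of steady states. We obtain no rate of convergence, and we do not treat equality in
\eqref{threshold}, the vacuum $\mu=0$, or higher dimensions.

The proof follows the scheme of compactness and rigidity known from dispersive equations,
for example from the work of Y.\ Martel and F.\ Merle \cite{MM}. Compactness comes from the
classical energy-Casimir method \cite{Rein}. We then observe that a field which keeps changing
must keep exchanging energy with fast background stars, and that finite entropy forbids this.
The mechanism is S.\ Chandrasekhar's dynamical friction \cite{Ch}. That fast particles measure
an X-ray transform of the potential is an idea from inverse scattering \cite{EW,Nov}, and we
control their orbits with the maximal function estimate used by G.\ Crippa and C.\ De Lellis
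\cite{CDL}. The last ingredient is a Liouville theorem for steady states, Theorem
\ref{liouville}. Its difficulty is that stars, or holes in the background, can be trapped at
positive energy. We exclude them, without any loss in the constant, by sums of explicit
barriers built around geodesics with a common endpoint.

Section 2 collects facts about $\HH$ and the entropy. Section 3 constructs global solutions
and bounds them uniformly in time. We prove relaxation of the field in Section 4 and study
steady states in Section 5. Section 6 combines these results into the damping theorem.

\section{Background}

The plane $\HH$ has curvature $-1$, distance $d$, and area element $dx$. We write $z=(x,v)$
for points of $T\HH$, $dz=dx\,dv$ for the Liouville measure, and $a_\pm=\max(\pm a,0)$. If
$\theta$ is the polar angle of $v$, then $dv=dE\,d\theta$. We fix a cover of $\HH$ by unit discs
$B_i$ with bounded overlap. Summing local Sobolev inequalities over it shows that
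$W^{1,2}\subset L^q$ for $2\le q<\infty$, and that functions in $W^{2,2}$ are continuous and
vanish at infinity.

The spectral gap inequality \cite{McK} reads
\begin{equation}\label{gap}
\int|\nabla u|^2\,dx\ge\frac14\int u^2\,dx,\qquad u\in W^{1,2}.
\end{equation}
Thus for $0\le c<1/4$ the operator $(-\Delta-c)^{-1}$ maps $L^2$ boundedly into $W^{2,2}$ and
preserves positivity. For $c=0$ it is convolution with the kernel used in \cite{DILS},
$$
G(r)=\frac1{2\pi}\log\coth\frac r2,\qquad\text{and we set}\quad
J(r):=|G'(r)|=\frac1{2\pi\sinh r}.
$$
A uniform density on a disc exerts no force at the centre. Hence $\nabla U$ in \eqref{VP} is
the force of the full density $\int f\,dv$, computed as a limit over discs centred at the
point of observation. From $2t\le\log\frac{1+t}{1-t}\le\frac{2t}{1-t^2}$, with $t=e^{-r}$, we get
\begin{equation}\label{b}
G=bJ,\qquad 1-e^{-2r}\le b(r)\le1 .
\end{equation}

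The next lemma is the known injectivity of the X-ray transform, in the form we need.

\begin{lem}\label{xray}
If $w\in L^2(\HH)$ and $J*w=0$, then $w=0$.
\end{lem}
\begin{proof}
We use the Fourier transform on $\HH$ and its Plancherel theorem
\cite[Introduction, \S4]{Hel}. The spherical functions satisfy $\varphi_0>0$ and
$|\varphi_\xi(r)|\le C(1+r)e^{(|\operatorname{Im}\xi|-1/2)r}$. So convolution with $J$ is bounded
on $L^2$, with multiplier $\int_0^\infty\varphi_\xi(r)\,dr$. This function is analytic for
$|\operatorname{Im}\xi|<1/2$ and positive at $0$. Its real zeros are therefore isolated, and
they form a null set for the Plancherel measure.
\end{proof}

Throughout the paper $\mu$ is a $C^1$ bijection from $\R$ onto $(0,\infty)$ with
\begin{equation}\label{mu}
\mu'<0,\qquad |\mu'(E)|\le C(1+E)^{-4}\quad\text{for }E\ge0 .
\end{equation}
Its values for $E<0$ serve only to define the \emph{relative entropy}
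$$
\cS(f)=\int\beta(f,E)\,dz,\qquad
\beta(a,E)=\int_{\mu(E)}^a\big(E-\mu^{-1}(c)\big)\,dc .
$$
The function $\beta$ is non-negative and convex in $a\ge0$. For a Maxwellian it is a multiple of
$a\log(a/\mu)-a+\mu$. Bounded perturbations with compact support have finite entropy. Since
$\partial_E\beta=a-\mu(E)$, we have
\begin{equation}\label{shift}
0\le\beta(a,E-u)=\beta(a,E)-u\big(a-\mu(E)\big)+\int_0^u\big(\mu(E-t)-\mu(E)\big)\,dt .
\end{equation}

\begin{lem}\label{entropy}
Let $0\le f\le F$, $\mu(0)\le F$, and $S(x)=\int\beta(f,E)\,dv$. Then
\begin{gather}
(f-\mu)^2\le C\beta(f,E),\qquad Ef\le2\beta(f,E)+E\mu(E/2),\label{e1}\\
\Big(\int(f-\mu)_\pm\,dv\Big)^2\le4\pi F\,S,\label{e2}\\
\int|v|\,|f-\mu|\,dv\le C\big(S^{1/2}+S^{3/4}\big).\label{e3}
\end{gather}
\end{lem}
\begin{proof}
The first inequality holds because $\partial_a^2\beta=1/|\mu'(\mu^{-1}(a))|$ has a positive
lower bound on $(0,F]$. The second is \eqref{shift} with $u=E/2$.

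For $0<c<F$, let $m(c)$ be the measure of $\{v:\mu(E)<c<f\}$. On this set $E>\mu^{-1}(c)$.
As $dv=dE\,d\theta$, the integral of $E-\mu^{-1}(c)$ over it is at least $m(c)^2/(4\pi)$. So
$4\pi S\ge\int_0^Fm^2\,dc$, while $\int(f-\mu)_+dv=\int_0^Fm\,dc$. The Cauchy-Schwarz inequality
gives \eqref{e2}. The other sign is treated in the same way.

Taking $u=\pm\eps|v|$ in \eqref{shift}, with $0<\eps\le1$, bounds the left side of \eqref{e3}
by $S/\eps+C\eps$. This proves \eqref{e3} when $S\le1$. When $S>1$, interpolate between
$\int|f-\mu|\,dv\le CS^{1/2}$ and $\int|v|^2|f-\mu|\,dv\le CS$.
\end{proof}

A bounded $f\ge0$ of finite entropy thus has $f-\mu\in L^2$, which forces
$\|f\|_\infty\ge\mu(0)$. For $F\ge\mu(0)$ and $S_0<\infty$ we define
$$
\cK=\cK(F,S_0)=\{f:\ 0\le f\le F,\ \cS(f)\le S_0\},
$$
with the weak-$*$ topology of $L^\infty$. This set is invariant under isometries and convex.
By Fatou's lemma and convexity it is closed, so it is compact and metrizable. For $f\in\cK$ put
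$$
U[f]=(-\Delta)^{-1}\rho,\qquad j=\int v\,(f-\mu)\,dv,\qquad
\dot U[f]=-(-\Delta)^{-1}\operatorname{div}j .
$$

\begin{lem}\label{compact}
The affine maps $U:\cK\to W^{2,2}$ and $\dot U:\cK\to L^2$ are bounded, and continuous for the
weak topologies of their targets. In particular, $U$ is continuous into $C_{\rm loc}$ and
into $W^{1,q}_{\rm loc}$ for every $q<\infty$.
\end{lem}
\begin{proof}
By Lemma \ref{entropy}, $\rho$ is bounded in $L^2$ and $j$ in $L^2+L^{4/3}$. Both depend
continuously on $f$ as distributions, since \eqref{e1} controls large velocities locally in
$x$. The operator $\nabla(-\Delta)^{-1}$ maps $L^2$ into $L^2\cap L^4$, so its adjoint maps
$L^2+L^{4/3}$ into $L^2$. The last assertion is Rellich's theorem.
\end{proof}

\section{Equations of motion, free energy and global solutions}

A \emph{solution} on an interval $I$ is a weak-$*$ continuous map $f:I\to L^\infty$ that
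satisfies \eqref{VP} in the sense of distributions, with $U=U[f]$, and sends each compact
subinterval into some set $\cK$. A \emph{steady state} is a solution independent of time. In
this section we show that solutions exist and stay in a single set $\cK$. Uniqueness will not
be needed, because our results apply to every solution.

\subsection{Equations of motion}

A star moves according to $\nabla_t\dot X=\nabla U(t,X)$. We write $Z_t=(X_t,\dot X_t)$ for the
flow starting at time $0$, and $H=E-U$.

\begin{lem}\label{flow}
Let $U\in L^\infty_{\rm loc}(I;W^{2,2})$, with $0\in I$. Then almost every orbit is defined on
all of $I$, and the maps $Z_t$ are invertible and measure preserving. Every locally bounded,
weak-$*$ continuous solution of the transport equation in \eqref{VP} satisfies
$f(t)\circ Z_t=f(0)$. If $U$ is continuous and $\partial_tU\in L^1_{\rm loc}$, then along almost
every orbit
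\begin{equation}\label{dH}
\frac{dH}{dt}=-\partial_tU(t,X_t).
\end{equation}
\end{lem}
\begin{proof}
In canonical coordinates on $T^*\HH\simeq\R^4$, the Hamiltonian vector field is divergence
free and lies in $L^\infty_{\rm loc}(W^{1,2}_{\rm loc})$. Such a field has a unique maximal
regular flow, which preserves the measure on its domain, and locally bounded solutions of
its transport equation are renormalized \cite{DL1,ACF}. Along an orbit,
$$
\Big|\frac d{dt}\log(1+|v|)\Big|\le1+\frac{|\nabla U|^3}{(1+|v|)^3}.
$$
The last term is integrable over $T\HH$, locally uniformly in time, and hence along almost
every orbit. So the speed stays finite and the orbits are complete in both time directions.

By renormalization, the product of two locally bounded solutions is a solution. Let $A$ be a
set of points whose orbits stay in a given compact set up to time $t$. Multiplying $f$ by
the indicator function of $Z_s(A)$, we get $\int_{Z_t(A)}f(t)=\int_Af(0)$, and therefore
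$f(t)\circ Z_t=f(0)$. Finally, the chain rule for $U(t,X_t)$ follows by mollifying $U$, since the
flow preserves the measure. This gives \eqref{dH}.
\end{proof}

\subsection{Free energy and global existence}

The free energy is
$$
\cF(f)=\cS(f)-\tfrac12\|\nabla U[f]\|_2^2 .
$$
By \eqref{gap} and \eqref{e2}, every $f\in\cK(F,S_0)$ satisfies
\begin{equation}\label{coercive}
\tfrac12\|\nabla U[f]\|_2^2\le2\|\rho\|_2^2\le8\pi F\,\cS(f).
\end{equation}

\begin{thm}\label{exist}
Let $\mu(0)<1/(8\pi)$, and let $f_0\ge0$ be bounded and of finite entropy. Then there is a
solution on $[0,\infty)$ with $f(0)=f_0$. Every such solution conserves $\cF$, satisfies
$\partial_tU=\dot U[f]$, and stays in $\cK(\|f_0\|_\infty,S_0)$ for some $S_0<\infty$.
\end{thm}
\begin{proof}
We first show that $\cF$ controls $\cS$. Fix $F_1\in(\mu(0),1/(8\pi))$ and write
$f=\min(f,F_1)+f_2$. The first term has entropy at most $\cS(f)$. By \eqref{e1} we have
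$f_2\in L^1$, and by \eqref{e2} the density $\rho_2=\int f_2\,dv$ satisfies
$$
\|\nabla(-\Delta)^{-1}\rho_2\|_2\le C\|\rho_2\|_{4/3}\le C\|f_2\|_1^{1/2}\cS(f)^{1/4}.
$$
Applying \eqref{coercive} to $\min(f,F_1)$, we obtain
\begin{equation}\label{coercive2}
\cF(f)\ge\cS(f)-\Big(\sqrt{8\pi F_1\cS(f)}+C\|f_2\|_1^{1/2}\cS(f)^{1/4}\Big)^2 .
\end{equation}
A measure-preserving flow conserves $\|f\|_\infty$ and $\|f_2\|_1$. So an upper bound for $\cF$
gives one for $\cS$.

Let $f$ be a solution. Integration in $v$, justified by \eqref{e1} and \eqref{e2}, gives
$\partial_t\rho+\operatorname{div}j=0$, that is, $\partial_tU=\dot U[f]$. Along orbits,
$\frac d{dt}\beta(f,E)=(f-\mu)\,v\cdot\nabla U$, and this is integrable over $T\HH$ by
\eqref{e3}. Hence
$$
\frac d{dt}\cS(f)=\int j\cdot\nabla U\,dx=\int\rho\,\partial_tU\,dx
=\frac12\frac d{dt}\|\nabla U\|_2^2 .
$$
This proves the assertions about all solutions.

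To construct one, take times $t_k=k/n$. On $[t_k,t_{k+1}]$ define $f^n$ by transporting
$f^n(t_k)$ in the frozen potential $U_k=U[f^n(t_k)]$. By Lemma \ref{flow}, the integral of
$\beta(f^n,E-U_k)$ is constant on this interval. Use \eqref{shift} with $u=U_k$. Its last term is
integrable and independent of $f^n$. On every bounded set $B\subset T\HH$, \eqref{e2} gives
$\int_B|U_k||f^n-\mu|\le C\|U_k\|_2(\int_B\beta(f^n,E))^{1/2}$. It follows that the entropy stays
finite and that $\cS(f^n)-\int\rho^nU_k\,dx$ is constant. Therefore
$$
\cF(f^n(t))=\cF(f^n(t_k))-\tfrac12\big\|\nabla(U[f^n(t)]-U_k)\big\|_2^2\le\cF(f_0).
$$
By \eqref{coercive2}, all $f^n(t)$ lie in one set $\cK$. For each test function $\zeta$, the maps
$t\mapsto\int f^n\zeta\,dz$ are uniformly Lipschitz. A subsequence thus converges in $\cK$,
locally uniformly in time, and Lemma \ref{compact} lets us pass to the limit in the equation.
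\end{proof}

\section{Relaxation of the gravitational field}

We now show that the field of any solution becomes stationary.

\begin{thm}\label{relax}
Let $\mu(0)<1/(8\pi)$ and let $f$ be a solution on $[0,\infty)$. For any times $t_n\to\infty$
and isometries $\phi_n$ of $\HH$, a subsequence of $U(t_n)\circ\phi_n$ converges to the potential
of a steady state $\bar f$ with $\|\bar f\|_\infty\le\|f(0)\|_\infty$. The convergence holds
locally uniformly and in $W^{1,q}_{\rm loc}$ for every $q<\infty$.
\end{thm}

The proof rests on a dispersive estimate for beams of stars in a field that is not known to
decay.

\subsection{Preliminary estimates}

Let $L(t,x)$ be the supremum of the averages of $|\nabla U(t)|+|\nabla^2U(t)|$ over the discs
$B(x,r)$, $r\le2$. We use the precise representative of $\nabla U(t)$ and set $L=\infty$ outside
its Lebesgue points. Then $|\nabla U|\le L$, and $\sup_t\|L(t)\|_2<\infty$ by Theorem \ref{exist}
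and the maximal inequality. If $\xi$ is a vector field that is bounded in $C^1$ within distance
$2$ of the points $x$ and $x'$, then
\begin{equation}\label{lip}
|(\xi\cdot\nabla U)(t,x)-(\xi\cdot\nabla U)(t,x')|\le C\,d(x,x')\big(L(t,x)+L(t,x')\big).
\end{equation}
For $d(x,x')\le1$ this is the pointwise inequality for Sobolev functions, see \cite{CDL}.
Otherwise it follows from $|\nabla U|\le L$.

We label orbits by their values at time $0$. Given $t_0\ge0$, $x_0\in\HH$, and $R,P>0$, the
\emph{beam} $A$ is the set of orbits that at time $t_0$ lie over $B(x_0,R)$ and have speed in
$[P,2P]$. For $t\ge0$ and a small constant $\eta>0$, let
$$
A_t=\Big\{z\in A:\ \Big|\int_{t_0}^tL(s,X_s(z))\,ds\Big|\le\eta P\Big\},
\qquad A^*=\bigcap_{t\ge0}A_t .
$$
Let $N_t(x)$ be the measure of $\{v:(x,v)\in Z_t(A_t)\}$, and put
$\cD=\int_0^\infty\!\int LN_t\,dx\,dt$.

\begin{lem}\label{beam}
There is an absolute constant $\eta\in(0,1/4)$ for which
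\begin{gather}
\|N_t\|_\infty\le C_RP^2e^{-P|t-t_0|/2},\qquad
\|N_t\|_2\le C_RP^2e^{-P|t-t_0|/4},\label{disp}\\
\eta P\,|A\setminus A^*|\le\cD\le C_RP\sup_t\|L(t)\|_2 .\label{lost}
\end{gather}
\end{lem}
\begin{proof}
It suffices to prove the first inequality. The second then follows from
$\|N_t\|_1\le C_RP^2$, and it implies the upper bound for $\cD$. The lower bound holds because
$\int1_{A_t}(z)L(t,X_t(z))\,dt\ge\eta P$ for almost every $z\in A\setminus A^*$. By rescaling
time and covering the disc, we may assume that $P=1$ and $R=\eta$.

Fix $t$ and $x$, and take a geodesic through $x$ and $x_0$. Let $y$ be the hyperbolic sine of
the signed distance to it, and $\ell$ the arclength coordinate of the projection onto it. The
metric is $dy^2/(1+y^2)+(1+y^2)\,d\ell^2$, the field $\partial_\ell$ is Killing, and the Hessian
of $y$ is $y$ times the metric. An orbit with speed $p$ therefore satisfies
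\begin{equation}\label{fermi}
y''=p^2y+\nabla y\cdot\nabla U,\quad \ell'=\frac m{1+y^2},\quad
m'=\partial_\ell\cdot\nabla U,\quad p^2=\frac{y'^2+m^2}{1+y^2}.
\end{equation}
Consider orbits of $A_t$ that are at $x$ at time $t$. Reversing time if necessary, parametrize
them by $s\in[0,s_1]$, $s_1=|t-t_0|$, so that they start at $x$. The speed of each stays within
$\eta$ of a constant $p_0\in[1,2]$. We have $y(0)=0$ and $|y(s_1)|\le\sinh\eta$. Since $p\ge1/2$,
the Dirichlet Green function of $-\partial_s^2+p^2$ is at most $1$. Hence
$\sup|y|\le\sinh\eta+\eta(1+\sup|y|)$, which gives $|y|\le3\eta$.

Take two such orbits with the same value of $m(0)$. Let $Y,\Lambda,M$ be the differences of their
coordinates $y,\ell,m$, and let $p_0$ belong to the first orbit. Put
$$
u_\pm=Y'\pm p_0Y,\qquad \Sigma=|u_+|+|u_-|+|\Lambda|+|M| .
$$
By \eqref{lip} and \eqref{fermi}, there is a function $g\ge0$ with $\int g\,ds\le2\eta$ such that
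$$
|u_+'-p_0u_+|+|u_-'+p_0u_-|+|\Lambda'-M|+|M'|\le C(\eta+g)\Sigma .
$$
Moreover $\Lambda(0)=M(0)=0$, $u_\pm(0)=Y'(0)$, and $|u_+(s_1)|\le C$. Let
$K=\sup_se^{-s/2}\Sigma(s)$. Integrating the equation for $u_+$ backward from $s_1$, and the others
forward from $0$, we find
$$
e^{-s/2}|u_+|\le Ce^{-s_1/2}+C\eta K,\qquad
e^{-s/2}\big(|u_-|+|\Lambda|+|M|\big)\le|u_+(0)|+C\eta K .
$$
For small $\eta$ this yields $|Y'(0)|\le K\le Ce^{-s_1/2}$. Now $(y'(0),m(0))$ are orthonormal
coordinates for the velocity at $x$, and $|m(0)|\le3$. Fubini's theorem gives
$N_t(x)\le Ce^{-s_1/2}$.
\end{proof}

Suppose that $A_n$ are beams with fixed $R$ and $P$, arbitrary centres, and times
$t_n\to\infty$. Their measures are bounded. By \eqref{disp} at $t=0$, the part of $A_n^*$ in any
compact set has measure tending to zero. Consequently
\begin{equation}\label{weak}
\int_{A_n^*}|\zeta|\,dz\longrightarrow0\qquad\text{for every }\zeta\in L^2(T\HH).
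\end{equation}

Let $\Omega\subset\cK$ be the set of all limits of sequences $f(t_n)\circ\phi_n$, where
$t_n\to\infty$ and the $\phi_n$ are isometries, acting on $T\HH$.

\begin{prop}\label{static}
We have $\dot U[g]=0$ for every $g\in\Omega$.
\end{prop}
\begin{proof}
Let $f(t_n)\circ\phi_n\to g$. Fix a point $o$ and numbers $R,P>0$, and let $A_n$ be the beam
with time $t_n$ and centre $\phi_n(o)$. On $\mathcal A=\bigcup_nA_n^*$ we have
$\int_0^\infty|\nabla U(t,X_t)|\,dt\le2\eta P$. So the speed stays in $[P/2,3P]$, and the kinetic
energy $E_t$ has a limit $E_\infty$. Since $f$ is constant along orbits, Fatou's lemma and
\eqref{e1} give
$$
\int_{\mathcal A}|f(0)-\mu(E_\infty)|^2\,dz\le\sup_t\|f(t)-\mu\|_2^2<\infty .
$$
The same bound holds with $E_0$ in place of $E_\infty$. As $\mu'<0$, we conclude that
$E_\infty-E_0\in L^2(\mathcal A)$, so that $\int_{A_n^*}|E_\infty-E_0|\,dz\to0$ by \eqref{weak}.
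By \eqref{disp},
$$
\int_{A_n^*}\big(|U|+|\partial_tU|\big)(t,X_t)\,dz\le C_RP^2e^{-P|t-t_n|/4}.
$$
We may thus integrate \eqref{dH} over $[0,\infty)$, and obtain
\begin{equation}\label{nowork}
\int_{A_n^*}\Big|\int_0^\infty\partial_tU(t,X_t)\,dt\Big|\,dz\longrightarrow0 .
\end{equation}
This holds for each fixed $P$, and hence also for $P=P_n$ if $P_n\to\infty$ slowly enough. We
make such a choice.

Pull the orbits back by $\phi_n$, use the time $s=P_n(t-t_n)$, and label them by their values at
$s=0$. The rescaled flow $\hat Z^n_s=(\hat X^n_s,\partial_s\hat X^n_s)$ preserves the measure.
The beam becomes $\hat A=\{x\in B(o,R),\ 1\le|v|\le2\}$, and $A_n^*$ becomes a subset $\hat A_n$.
By \eqref{lost}, both $|\hat A\setminus\hat A_n|$ and the integral of the size of the
acceleration over all $s$ and over $\hat A_n$ are $O(P_n^{-2})$. By Gronwall's inequality,
$\hat Z_s^n$ converges in measure on $\hat A$ to the geodesic flow, for each $s$.

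Let $\chi=\chi(x)$ be bounded. The image of $\chi1_{\hat A_n}$ under $\hat Z^n_s$ converges weakly
in $L^2$ to the image of $\chi1_{\hat A}$ under the geodesic flow. The norms converge too, so
the convergence is strong. The velocities are bounded, and so the velocity integrals of these
functions converge strongly in $L^2(\HH)$. By \eqref{disp}, their norms are at most
$Ce^{-|s|/4}$.

On the other hand, the transport equation shows that $f(t_n+s/P_n)\circ\phi_n\to g$. By Lemma
\ref{compact}, $\partial_tU(t_n+s/P_n)\circ\phi_n$ converges weakly in $L^2$ to $w=\dot U[g]$.
The rescaling divides the left side of \eqref{nowork} by $P_n$. Dominated convergence in $s$
now gives
$$
0=\int_{\hat A}\chi(x)\int_\R w\big(\exp_x(sv)\big)\,ds\,dz
=4\pi\int_{B(o,R)}\chi\,(J*w)\,dx .
$$
Since $\chi$ and $R$ are arbitrary, Lemma \ref{xray} yields $w=0$.
\end{proof}

\subsection{Proof of Theorem \ref{relax}}

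As at the end of the proof of Theorem \ref{exist}, a subsequence of $f(t_n+\cdot)\circ\phi_n$
converges in $\cK$, locally uniformly in time, to a solution $f_\infty:\R\to\Omega$. By
Proposition \ref{static}, its potential $U_\infty$ does not depend on time. The averages
$k^{-1}\int_0^kf_\infty(t)\,dt$ lie in $\cK$ and have potential $U_\infty$. They solve the
stationary transport equation up to the error $(f_\infty(0)-f_\infty(k))/k$. Any limit point
$\bar f$ as $k\to\infty$ is therefore a steady state with potential $U_\infty$. Lemma
\ref{compact} gives the convergence of the potentials. \hfill$\square$

\section{Steady states}

In this section we determine the largest bound on the phase-space density under which no
stationary structure exists.

\begin{thm}\label{liouville}
If $f$ is a steady state with $\|f\|_\infty<1/(8\pi)$, then $f=\mu$.
\end{thm}

\begin{prop}\label{galaxy}
If $\mu(0)<1/(8\pi)<F$, then there are steady states with $\|f\|_\infty=F$, $U\ne0$, and
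arbitrarily small entropy.
\end{prop}

We use the half-plane model $\{x_2>0\}$, with the orthonormal frame $\e_1=-x_2\partial_{x_2}$,
which points down, and $\e_2=x_2\partial_{x_1}$. Write
$$
v=|v|(\cos\theta\,\e_1+\sin\theta\,\e_2),\qquad \n=-\sin\theta\,\e_1+\cos\theta\,\e_2 .
$$
With arclength as the parameter, the equations of motion are
\begin{equation}\label{angle}
x_1'=x_2\sin\theta,\qquad x_2'=-x_2\cos\theta,\qquad
\theta'=-\sin\theta+\frac{\nabla U\cdot\n}{|v|^2}.
\end{equation}

\subsection{Barriers and escaping orbits}

For the point $x=(0,1)$ define the closed regions
$$
D^\pm(x)=\big\{y\in\HH:\ \tfrac14y_1^2+y_2^2\le1,\ \ \pm y_1\ge-\tfrac34(1-y_2)\big\}.
$$
For a general point $x$, let $D^\pm(x)$ be their images under the isometry
$y\mapsto(x_1+x_2y_1,x_2y_2)$. Put $\theta_0=\arcsin\frac35$.

\begin{lem}\label{escape}
Let $U\in C^1$ be independent of time, and consider an orbit that starts at $x$ with
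$0<\pm\theta<\pi/2$. Suppose that, on its energy surface and over an open set
$O\supset D^\pm(x)$, the speed has a positive lower bound and
\begin{equation}\label{bend}
\sgn(\theta)\,\nabla U\cdot\n<\tfrac35|v|^2\qquad
\text{whenever }\theta_0\le|\theta|\le\pi/2 .
\end{equation}
Then the orbit tends to infinity as $t\to\infty$.
\end{lem}
\begin{proof}
We may take $x=(0,1)$ and the sign $+$. While the orbit is in $O$, \eqref{angle} gives
$|\theta|'<\frac35-|\sin\theta|$ for $\theta_0\le|\theta|\le\pi/2$. Hence
$-\theta_0\le\theta\le\max(\theta_0,\theta(0))$. Also $(\sin\theta-\frac35)/x_2$ decreases wherever
it is non-negative, so $\sin\theta\le\frac35+\frac25x_2$. Integrating $dx_1/dx_2=-\tan\theta$, we get
$$
-\tfrac34(1-x_2)\le x_1\le\sqrt{(1-x_2)(4+x_2)}\le2\sqrt{1-x_2^2}.
$$
Thus the orbit stays in $D^+(x)$ and never leaves $O$. Since $\cos\theta$ and the speed have
positive lower bounds, $x_2\to0$.
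\end{proof}

For $a\in\R$ let $s=(x_1-a)/x_2$, the hyperbolic sine of the signed distance to the geodesic
$x_1=a$, and let $q=s^2+\frac32$. To a finite measure $\nu\ge0$ on $\R$ we attach the functions
$$
\Psi(x)=\int q^{-1/4}\,d\nu(a),\qquad T(x)=\int\mathsf t(q)\,d\nu(a),\qquad
\mathsf t(q)=q^{-1/4}\Big(1+\frac1{3q}\Big),
$$
and $\Theta^\pm(x)=\sup_{D^\pm(x)}T$. The function $\mathsf t$ decreases and
$\mathsf t(3/2)<1.11$, so
\begin{equation}\label{order}
\Psi\le T\le\Theta^\pm\le2\nu(\R).
\end{equation}

\begin{lem}\label{barrier}
We have $0\le-\Delta\Psi\le\frac25\Psi$, $|\nabla\Psi|\le\frac12\Psi$, $\e_1\Psi\le0$, and
\begin{gather}
\tfrac{59}{54}\Psi+\tfrac12\e_1\Psi+\tfrac23|\e_2\Psi|\le T,\label{T}\\
\Theta^++\Theta^-\le-8\Delta\Psi .\label{Theta}
\end{gather}
\end{lem}
\begin{proof}
Each inequality is preserved under superposition, so we may take $\nu=\delta_a$. We have
$\e_1s=s$ and $\e_2s=1$, and $\Delta=\partial_s(1+s^2)\partial_s$ on functions of $s$. Therefore
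$$
\e_1\Psi=-\frac{s^2}{2q}\Psi,\qquad \e_2\Psi=-\frac s{2q}\Psi,\qquad
-4\Delta\Psi=\omega(q):=q^{-1/4}\Big(1+\frac3q-\frac{15}{4q^2}\Big).
$$
The last bracket increases from $4/3$ at $q=3/2$ to $8/5$ at $q=5/2$, and then decreases to $1$.
This gives the first three assertions. Inequality \eqref{T} reduces to
$17s^2-36|s|+21\ge0$, which holds because the discriminant is negative.

For \eqref{Theta} we may assume by symmetry that $x=(0,1)$ and $a\ge0$, so that
$q=a^2+\frac32$. If $a\ge2$ and $y\in D^+(x)$, then $y_1+\sqrt{a^2-4}\,y_2\le a$ by the
Cauchy-Schwarz inequality, and so $s(y)^2\ge a^2-4$. If $a\ge3/4$ and $y\in D^-(x)$, then
$a-y_1\ge ay_2$, and so $s(y)^2\ge a^2$. Thus
$$
\Theta^\pm\le\mathsf t(3/2)<1.11,\qquad
\Theta^-\le\mathsf t(q)\ \text{ if }q\ge\tfrac{33}{16},\qquad
\Theta^+\le\mathsf t(q-4)\ \text{ if }q\ge\tfrac{11}2 .
$$
We must show that $\Theta^++\Theta^-\le2\omega(q)$. For $q\le33/16$ this follows from
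$\omega(q)\ge\frac43(16/33)^{1/4}>1.11$. For larger $q$, put $\zeta=1/q$ and consider the concave
function
$$
\Pi(\zeta):=q^{1/4}\big(2\omega(q)-\mathsf t(q)\big)=1+\tfrac{17}3\zeta-\tfrac{15}2\zeta^2 .
$$
On $[2/11,1/2]$ it dominates the convex function $1.11\,\zeta^{-1/4}$. Indeed, at the two
endpoints $\Pi$ exceeds $1.78$ and $1.95$, while the other function is less than $1.71$ and
$1.33$. On $[0,2/11]$ it dominates the convex function
$$
q^{1/4}\mathsf t(q-4)=(1-4\zeta)^{-1/4}+\tfrac13\zeta(1-4\zeta)^{-5/4},
$$
because the two agree at $0$ and we have just checked the inequality at $2/11$.
\end{proof}

\begin{lem}\label{gradient}
Let $V\ge0$ be of class $C^1$, and suppose that
$0\le-\Delta V\le\frac14V+\frac45\Psi+\sigma$, where $\sigma\ge0$ is bounded. Then
$$
|\nabla V|\le\tfrac98V+\tfrac19\Psi+J*\sigma .
$$
\end{lem}
\begin{proof}
By the Riesz decomposition, $V=G*(-\Delta V)+V_0$ with $V_0\ge0$ harmonic, and the Poisson
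formula gives $|\nabla V_0|\le V_0$. Take polar coordinates $(r,\alpha)$ around $x$, with $\alpha$
measured from $\nabla V(x)$. By \eqref{b},
$$
|\nabla V(x)|-V(x)\le\frac1{2\pi}\int_0^\infty\!\!\int_0^{2\pi}
\big(\cos\alpha-b(r)\big)_+\big(\tfrac14V+\tfrac45\Psi+\sigma\big)\,d\alpha\,dr .
$$
The term with $\sigma$ is at most $J*\sigma$. The circular means of $V$ do not exceed $V(x)$, and
$(\cos\alpha-b)_+\le e^{-2r}$, so the term with $V$ is at most $V(x)/8$. Finally,
$\arccos t\le\frac\pi2\sqrt{1-t}$ on $[0,1]$, whence
$$
\frac1{2\pi}\int_0^{2\pi}(\cos\alpha-b)_+\,d\alpha=\frac1\pi\int_b^1\arccos t\,dt
\le\frac13e^{-3r}.
$$
Since $\Psi\le e^{r/2}\Psi(x)$ on the circle of radius $r$, the term with $\Psi$ is at most
$\frac8{75}\Psi(x)\le\frac19\Psi(x)$.
\end{proof}

\subsection{Proof of Theorem \ref{liouville}}

Put $F=\|f\|_\infty\ge\mu(0)$ and $\lambda=8\pi F<1$. Let
$$
h=\big(f-\mu(H)\big)1_{\{H>0\}} .
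$$
Then $|h|\le F$. Also $h\in L^2(T\HH)$, by \eqref{e1} and the bound
$|\mu(H)-\mu(E)|\le C|U|(1+E)^{-4}$. Since $dv=dH\,d\theta$ and $H\ge-U$,
\begin{equation}\label{rho}
\rho=\int_{H\le0}f\,dv-2\pi\int_0^{U_-}\mu(t)\,dt+\int h\,dv .
\end{equation}
The first term lies between $0$ and $\frac\lambda4U_+$, and the second between
$-\frac\lambda4U_-$ and $0$. If $h=0$, then $\int|\nabla U|^2=\int\rho U\le\frac\lambda4\int U^2$.
By \eqref{gap} this gives $U=0$, and then $f=\mu$. So it is enough to prove that $h=0$.

For $\delta>0$ the set $\{|h|>\delta\}$ is invariant and has finite measure. By Poincar\'e's
recurrence theorem, $\{h\ne0\}$ agrees up to a null set with a set $\cT$ of points whose orbits
tend to infinity in neither time direction. We discard further null sets from $\cT$ when needed.

\smallskip
\emph{Step 1: the energy is bounded on $\cT$.} Let $\gamma$ be a unit-speed curve of length at
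most $1$ with $d(\gamma(\ell),\gamma(\ell'))\ge|\ell-\ell'|/2$. For $d(x,x')\le1$ we have
$$
\int J(d(x,y))\,J(d(x',y))\,dy\le C\big(1+|\log d(x,x')|\big).
$$
The Cauchy-Schwarz inequality then gives $\int_\gamma J*|\rho|\le C\|\rho\|_2$. Recall that
$|\nabla U|\le J*|\rho|$.

Given an orbit with $H>\|U\|_\infty$, choose half-plane coordinates in which it starts with
$\theta=0$. As long as $|\theta|\le\pi/3$, the $1$-Lipschitz function $\log x_2$ decreases at rate at
least $1/2$, so the above bound applies to all arcs of length at most $1$. By \eqref{angle},
$|\theta|'\le-\frac12|\theta|+|\nabla U|/|v|^2$, and hence
$|\theta|\le C\|\rho\|_2/(H-\|U\|_\infty)$. For large $H$ this is less than $\pi/3$, so the bound
persists and the orbit tends to infinity.

Thus $H$ is bounded on $\cT$, and $\rho\in L^2\cap L^\infty$ by \eqref{rho}. Local elliptic
estimates show that $U\in C^1$ and that $|U|+|\nabla U|\to0$ at infinity. From now on we fix
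half-plane coordinates and a number $\tau>0$. Let $r$ be the distance to a fixed point. Outside a
large disc, orbits with $H>\tau$ satisfy
$$
\frac{d^2}{dt^2}\cosh r\ge\big(|v|^2-|\nabla U|\big)\cosh r\ge\tau\cosh r .
$$
An orbit that visits this region therefore escapes in at least one time direction. So
$\cT_\tau:=\cT\cap\{H>\tau\}$ is a bounded subset of $T\HH$.

\smallskip
\emph{Step 2: a small barrier for the low energies.} Let
$$
\rho_\tau=\int_{H\le\tau}|h|\,dv,\qquad
u=\big(-\Delta-\tfrac\lambda4\big)^{-1}\rho_\tau,\qquad \Gamma=J*(-\Delta u).
$$
Then $u\ge0$ is superharmonic and of class $C^1$, and both $u$ and $|\nabla u|$ are at most
$\Gamma$. We have $\rho_\tau\le\tau/4$ and
$$
\|u\|_{W^{2,2}}^2\le C\|\rho_\tau\|_2^2\le C\tau\int_{H\le\tau}h^2\,dz=o(\tau)
\qquad(\tau\to0).
$$
Put $\eps=(1-\lambda)/3$. We claim that there are non-zero measures $\nu=\nu_\tau$ with
\begin{equation}\label{small}
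4\Gamma\le\eps(\tau+\Psi),\qquad \nu_\tau(\R)\to0\quad\text{as }\tau\to0 .
\end{equation}
To see this, split the convolution defining $\Gamma$ at distance $\eps/2$. Outside we use
$J\le C_\eps G$. Inside we use $-\Delta u\le(u+\tau)/4$ and the superharmonicity of $u$. This gives
$4\Gamma\le C_1u+\eps\tau/2$, with $C_1$ independent of $\tau$. Let $u_i=\sup_{B_i}u$ and
$I=\{i:C_1u_i>\eps\tau/2\}$. Then
$$
\sum_{i\in I}u_i\le\frac C\tau\sum_iu_i^2\le\frac C\tau\|u\|_{W^{2,2}}^2\longrightarrow0 .
$$
Let $a_i$ be the first coordinate of the centre of $B_i$. For $a=a_i$ we have $q^{-1/4}\ge1/2$ on
$B_i$. Hence $\nu=\tau\delta_0+(2C_1/\eps)\sum_{i\in I}u_i\delta_{a_i}$ satisfies \eqref{small}.

\smallskip
\emph{Step 3: comparison with the potential.} Set $\Theta(z)=\Theta^\pm(x)$ when
$\pm\sin2\theta>0$. Each sign occurs on a set of angles of measure $\pi$, and $\Theta$ is even in
$v$. Since $\cT_\tau$ is bounded and $\Theta\ge\Psi>0$, there is a least $M\in[0,\infty)$ such that
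$$
H\le M\Theta\qquad\text{almost everywhere on }\cT_\tau .
$$
We will show that $M\le1$. The definition of $M$ implies
$$
\int|h|\,dv\le\rho_\tau+\frac\lambda8\sum_\pm(M\Theta^\pm-U_-)_+ .
$$
By \eqref{order}, $U_-+(M\Theta^\pm-U_-)_+\le M\Theta^\pm+(U+\lambda M\Psi)_-$. Inserting these
bounds in \eqref{rho} and using \eqref{Theta}, we find
\begin{equation}\label{twosided}
-\rho_\tau+\lambda M\Delta\Psi-\tfrac\lambda4(U+\lambda M\Psi)_-\ \le\ \rho\ \le\
\tfrac\lambda4U_++\rho_\tau-\lambda M\Delta\Psi .
\end{equation}
Let $V=U+\lambda M\Psi+u$. The lower bound gives
$$
-\Delta V\ge\tfrac\lambda4\big(u-(V-u)_-\big)\ge-\tfrac\lambda4V_- .
$$
On $\{V<0\}$ both $V_-$ and $\lambda M\Psi$ are at most $U_-$. As $|\nabla\Psi|\le\Psi$, it follows
that $V_-\in W^{1,2}$. Testing with $V_-$ yields $\int|\nabla V_-|^2\le\frac\lambda4\int V_-^2$, so
$V_-=0$ by \eqref{gap}. Thus $V$ is non-negative and superharmonic, and $U_+\le V$. The upper
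bound in \eqref{twosided} and Lemma \ref{barrier} now give
$$
-\Delta V\le\tfrac14V+\tfrac45\lambda M\Psi+2(-\Delta u).
$$
By Lemma \ref{gradient}, applied with the measure $\lambda M\nu$,
\begin{equation}\label{gradV}
|\nabla V|\le\tfrac98V+\tfrac19\lambda M\Psi+2\Gamma .
\end{equation}

\smallskip
\emph{Step 4: improvement of $M$.} We have $\frac12|v|^2=H+V-u-\lambda M\Psi$. For
$\theta_0\le|\theta|\le\pi/2$, inequality \eqref{gradV} and $\e_1\Psi\le0$ give
$$
\sgn(\theta)\nabla U\cdot\n\le\tfrac98V+3\Gamma
+\lambda M\big(\tfrac19\Psi+\tfrac35\e_1\Psi+\tfrac45|\e_2\Psi|\big).
$$
Together with \eqref{T}, this shows that
$$
\tfrac12|v|^2-\tfrac56\sgn(\theta)\nabla U\cdot\n\ge H-4\Gamma-\lambda MT .
$$
The right side is also a lower bound for $\frac12|v|^2$, for every $\theta$. If $H>\tau$, then by
\eqref{small} it exceeds $\eps H$ on the open set
$$
O=\big\{x:\ (\lambda M+\eps)T(x)<(1-2\eps)H\big\}.
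$$
So over $O$ the speed has a positive lower bound and \eqref{bend} holds.

Take $z\in\cT_\tau$ with $v\ne0$ and $\sin2\theta\ne0$. After reversing time if necessary, we have
$0<\pm\theta<\pi/2$ and $\Theta(z)=\Theta^\pm(x)$. If $(\lambda M+\eps)\Theta(z)<(1-2\eps)H$, then
$D^\pm(x)\subset O$ and the orbit escapes by Lemma \ref{escape}, which is impossible. The
minimality of $M$ therefore gives $(1-2\eps)M\le\lambda M+\eps$, that is, $M\le1$.

By \eqref{order}, $H\le\max(\tau,2\nu_\tau(\R))$ almost everywhere on $\cT$. Letting $\tau\to0$, we
get $H\le0$ there. But $H>0$ wherever $h\ne0$. Hence $h=0$ almost everywhere. \hfill$\square$

\subsection{Proof of Proposition \ref{galaxy}}

Put $c_0=2\pi\mu(0)<1/4$ and $c=2\pi F>1/4$. The radial solution of $-\Delta\varphi=c\varphi$ with
$\varphi(0)=1$ decreases up to a first zero $R_0<\infty$. The Green function $Q(r)$ of $-\Delta-c_0$
is positive, decreasing, and square integrable, and $Q'/Q\to-\infty$ as $r\to0$. Comparing the two
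ends of $(0,R_0)$, we find a radius $R$ at which $c_0\varphi'/\varphi=cQ'/Q$. For $\eps>0$ put
$u_0=\eps c\varphi(R)/c_0$ and
$$
U=u_0+\eps\big(\varphi-\varphi(R)\big)\quad(r\le R),\qquad U=u_0\,Q/Q(R)\quad(r\ge R).
$$
The choice of $R$ makes $U$ a $C^1$ function, and $-\Delta U=c_0\min(U,u_0)+c(U-u_0)_+$. Define
$$
f=\mu(H)\ \text{ for }H>0,\qquad f=\mu(0)\ \text{ for }-u_0<H\le0,\qquad
f=F\ \text{ for }H\le-u_0 .
$$
As a function of $H$, it solves the transport equation, and $\rho=-\Delta U$ by \eqref{rho}. The
set $\{H\le-u_0\}$ has measure $O(\eps)$. Outside it $\mu(E)\le f\le\mu(E-U)$, so that
$\beta(f,E)\le CU^2(1+E)^{-4}$. Hence $\cS(f)=O(\eps)$. \hfill$\square$

\section{Nonlinear stability}

We can now state the main theorem, followed by the instability result that complements it.

\begin{thm}\label{main}
Assume that, in $\HH$,
\begin{itemize}
\item the equilibrium $\mu$ satisfies \eqref{mu};
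\item the initial datum $f_0\ge0$ has finite relative entropy $\cS(f_0)$;
\item $F:=\|f_0\|_{L^\infty}<1/(8\pi)$.
\end{itemize}
Then \eqref{VP} has a solution on $[0,\infty)$ with $f(0)=f_0$. Every such solution satisfies
$\cS(f(t))\le\cS(f_0)/(1-8\pi F)$ for all $t\ge0$ and, as $t\to\infty$,
\begin{gather}
\|U(t)\|_{L^\infty}+\|\nabla U(t)\|_{L^q}\longrightarrow0\qquad(2<q<\infty),\label{field}\\
\sup_{y\in\HH}\int_{B(y,1)}\!\int|f(t,x,v)-\mu(E)|\,dv\,dx\longrightarrow0 .\label{strong}
\end{gather}
\end{thm}

\begin{prop}\label{jeans}
If $\mu(0)>1/(8\pi)$, then the linearization of \eqref{VP} at $\mu$ has a non-zero solution
$e^{\gamma t}h(x,v)$ with $\gamma>0$, $h$ bounded, and potential vanishing at infinity.
\end{prop}

\subsection{Proof of Theorem \ref{main}}

Finite entropy implies $\mu(0)\le F$. So existence and the entropy bound follow from Theorem
\ref{exist} and \eqref{coercive}. By Theorems \ref{relax} and \ref{liouville},
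$U(t_n)\circ\phi_n\to0$ locally uniformly and in $W^{1,q}_{\rm loc}$, for all times $t_n\to\infty$
and all isometries $\phi_n$. Hence $\|U(t)\|_\infty\to0$ and
$\sup_i\|\nabla U(t)\|_{L^q(B_i)}\to0$. By the Sobolev inequality on each $B_i$,
$$
\|\nabla U\|_{L^q}^q\le C\|U\|_{W^{2,2}}^2\,\sup_i\|\nabla U\|_{L^q(B_i)}^{q-2},
$$
which proves \eqref{field}.

For \eqref{strong}, fix $t_n\to\infty$ and $\phi_n$. Let $f_n=f(t_n+\cdot)\circ\phi_n$, and define
$\rho_n$ and $L_n$ in the same way. We use the averaging lemma \cite{DL2}: if
$(\partial_t+v\cdot\nabla_x)f_n=\operatorname{div}_va_n+b_n$, with $f_n,a_n,b_n$ bounded in
$L^2_{\rm loc}$, then $\int f_n\zeta(v)\,dv$ is precompact in $L^2_{\rm loc}$ for each
$\zeta\in C_c^\infty$. Our equation has this form in local coordinates, and \eqref{e1} controls
large velocities. So $\rho_n$ is precompact in $L^1_{\rm loc}(\R\times\HH)$, and its limit is $0$ by
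\eqref{field}. Being bounded in $L^2_{\rm loc}$, it tends to $0$ in $L^{3/2}_{\rm loc}$. Local
elliptic estimates and the maximal inequality then give
\begin{equation}\label{Lzero}
L_n\longrightarrow0\qquad\text{in }L^{3/2}_{\rm loc}(\R\times\HH).
\end{equation}

Fix a point $o$ and any $P>0$. Let $A_n$ be the beam with time $t_n$, centre $\phi_n(o)$, and
$R=1$, and let $\cD_n$ be the corresponding integral in Lemma \ref{beam}. For $|t-t_n|\le k$, the
function $N_t$ is bounded and supported in $B(\phi_n(o),1+3Pk)$. By \eqref{Lzero}, the
contribution of these times to $\cD_n$ tends to zero. By \eqref{disp}, the remaining times
contribute at most $C_Pe^{-Pk/4}$. Hence $\cD_n\to0$, and consequently
$$
|A_n\setminus A_n^*|\to0,\qquad \int_{A_n^*}|E_{t_n}-E_0|\,dz\le3P\cD_n\to0 .
$$
Since $f$ is constant along orbits,
$$
\int_{Z_{t_n}(A_n)}|f(t_n)-\mu|\,dz\le F|A_n\setminus A_n^*|
+\int_{A_n^*}|f_0-\mu|\,dz+C\int_{A_n^*}|E_{t_n}-E_0|\,dz .
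$$
The middle term tends to zero by \eqref{weak}. This proves \eqref{strong} with the velocities
restricted to $P\le|v|\le2P$. Slow stars contribute uniformly little because $f$ is bounded, and
fast stars because of \eqref{e1}. Summing over finitely many dyadic values of $P$ finishes the
proof. \hfill$\square$

\subsection{Proof of Proposition \ref{jeans}}

Choose $c\in(1/4,2\pi\mu(0))$, and let $\varphi$ be the radial solution of $-\Delta\varphi=c\varphi$
with $\varphi(0)=1$. It vanishes at infinity, and its mean over the circle of radius $r$ around $x$
is $\varphi(r)\varphi(x)$. For $\gamma>0$, the bounded function
$$
h=-\mu'(E)\Big(\varphi(x)-\int_0^\infty\gamma e^{-\gamma t}\varphi\big(\exp_x(-tv)\big)\,dt\Big)
$$
solves $(\gamma+\mathsf X)h+\mu'(E)\,v\cdot\nabla\varphi=0$. Its density is $\Phi(\gamma)\varphi$, where
$$
\Phi(\gamma)=\int|\mu'(E)|\Big(1-\int_0^\infty e^{-t}\varphi(t|v|/\gamma)\,dt\Big)\,dv .
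$$
The function $\Phi$ is continuous. It tends to $2\pi\mu(0)$ as $\gamma\to0$ and to $0$ as
$\gamma\to\infty$. So $\Phi(\gamma)=c$ for some $\gamma>0$, and then $e^{\gamma t}h$ solves the
linearized system with potential $e^{\gamma t}\varphi$. \hfill$\square$

\end{document}
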